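\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}

\begin{document}
\title{The list chromatic index of large complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
Suppose that every edge of a complete graph of even order $n$ is given a list of $n-1$ colors. Is there always a proper edge coloring from these lists? We prove that there is, provided that $n$ is large enough. This settles the List Edge Coloring Conjecture for all large complete graphs. More generally, we prove the conjecture for all regular graphs whose degree is sufficiently close to their order.

\section{Introduction}

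A {\em list assignment} $L$ for a simple graph $G$ gives each edge $e$ a set $L(e)$ of allowed colors. An {\em $L$-coloring} is a proper edge coloring in which every edge receives a color from its list. The {\em list chromatic index} $\chi'_\ell(G)$ is the least $k$ such that an $L$-coloring exists whenever all lists have size $k$. It is at least the chromatic index $\chi'(G)$, and the List Edge Coloring Conjecture asserts that the two are always equal.

For balanced complete bipartite graphs this is the Dinitz problem. It was solved by Galvin \cite{Galvin}, who proved the conjecture for all bipartite multigraphs. Kahn \cite{Kahn} showed that $\chi'_\ell(G)=(1+o(1))\Delta$ for graphs of maximum degree $\Delta$, and Molloy and Reed \cite{MR} sharpened the error term.

For complete graphs, H\"aggkvist and Janssen \cite{HJ} proved in 1997 that $\chi'_\ell(K_n)\le n$. This is the conjectured value when $n$ is odd, but it is one too large when $n$ is even. The even case has been approached by the polynomial method of Alon and Tarsi \cite{AT}, which requires a signed count of the $1$-factorizations of $K_n$ to be nonzero. In this way Schauz \cite{Schauz} settled the orders $p+1$, where $p$ is an odd prime, and recently Jafari \cite{Jafari} settled the orders $p-1$ and $2p$. These orders form a set of density zero.

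A related line of work fixes one set of colors and forbids a few of them on each edge. Casselgren and Pham \cite{CP} proved that a sparse precoloring of $K_{4r}$ extends to a proper $(4r-1)$-edge coloring that avoids sparse lists of forbidden colors. Their theorem is the starting point of the present paper, where the lists are arbitrary. Our main result is as follows.

\begin{theorem}\label{main}
There is a constant $\eps_0>0$ such that every $D$-regular graph $G$ of even order $n$ with $D\ge(1-\eps_0)n$ satisfies $\chi'_\ell(G)=D$. In particular, $\chi'_\ell(K_n)=n-1$ for all sufficiently large even $n$.
\end{theorem}

A $D$-regular graph of odd order $n$ has chromatic index $D+1$. It lies in a $(D+1)$-regular graph of order $n+1$: add a matching of size $(n-1-D)/2$ from the complement, and join a new vertex to all unmatched vertices. Moreover, a total coloring of $K_n$ is the same as an edge coloring of $K_{n+1}$. This gives the following.

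\begin{corollary}\label{cor}
Every $D$-regular graph $G$ of order $n$ with $D\ge(1-\eps_0)n$ satisfies $\chi'_\ell(G)=\chi'(G)$. For all sufficiently large $n$, the list total chromatic number of $K_n$ equals its total chromatic number.
\end{corollary}

For odd $n$, the second statement is the symmetric Dinitz problem: from any symmetric $n\times n$ array of $n$-sets one can select a symmetric array with no repetition in a row or column. For general graphs the two total chromatic numbers can differ, as shown by Noel \cite{Noel}. Our $\eps_0$ is extremely small, and the proof says nothing about small complete graphs.

Identical lists are not the only extremal case. Suppose that all lists share $D-2k$ colors, and that each vertex has $k$ further colors which appear only on its own edges. These colors can cover at most $(D-2k)n/2+kn=Dn/2$ edges, so each must be used to its full capacity. There is also a parity constraint: a color that cannot be used at one vertex must be missing at a second one. Much of the proof is concerned with these two phenomena.

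\section{Terminology, notation and proof outline}

Let $G$ be as in Theorem \ref{main}, with vertex set $V$, and let $L$ be a list assignment with lists of size $D$. Note that $1/n\le\eps_0$, so $n$ is large. For a color $c$, let $G_c$ be the graph of edges whose list contains $c$. A pair $(v,c)$ is a {\em slot}. Its {\em degree} $d_c(v)$ is the degree of $v$ in $G_c$, and we put $p_c(v)=d_c(v)/n$. Thus $\sum_c p_c(v)=D^2/n\le n$.

Partial colorings of $G$ are always proper and respect $L$. We write $C(v)$ for the set of colors currently used at $v$. We shall often give each vertex a set $P_v$ of colors, called its {\em palette}. If $c\in P_v\sm C(v)$, then the slot $(v,c)$ is {\em open}, and we also say that $c$ is open at $v$. To {\em discard} an open slot is to delete $c$ from $P_v$. The {\em excess} of $v$ is
$$\ex(v)=|P_v\cup C(v)|-D.$$
This is the number of open slots at $v$ minus the number of uncolored edges at $v$. It never decreases when more edges are colored.

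We write $a\ll b$ if $a$ is sufficiently small in terms of $b$. Constants in $O(\cdot)$ are absolute. A sequence of choices is made {\em evenly} if we always take an option that has so far been taken least often. If there are $N$ choices, each with at least $s$ options, then no option is taken more than $N/s+1$ times. We freely use Chernoff's and Azuma's inequalities, and the fact that a balanced bipartite graph has a perfect matching if every vertex is adjacent to at least half of the other side. We also need the following results.

\begin{theorem}[\cite{Galvin,BKW}]\label{galvin}
A bipartite graph has a proper edge coloring from given lists in each of the following cases.
\begin{itemize}
\item[(i)] Each vertex ranks its edges, and the size of each list exceeds the total number of edges that precede the edge at its two ends.
\item[(ii)] Each edge $uv$ has a list of size at least $\max\{d(u),d(v)\}$.
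\end{itemize}
Moreover, a $\Delta$-regular bipartite graph has rankings in which each edge is preceded by $\Delta-1$ edges in total.
\end{theorem}

\begin{theorem}[\cite{CP}]\label{cp}
There is $\alpha>0$ with the following property. Let $4\mid N$, and let $K_N$ be properly precolored from a set of $N-1$ colors, with at most $\alpha N$ precolored edges at each vertex and in each color. Forbid at most $\alpha N$ colors on each other edge, so that each color is forbidden on at most $\alpha N$ edges at each vertex. Then the precoloring extends to a proper $(N-1)$-edge coloring in which no edge has a forbidden color.
\end{theorem}

\begin{theorem}[\cite{EGJ}]\label{egj}
There is $a>0$ such that the following holds for large $\Delta$. Let $\mathcal H$ be a $3$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$ and at most $\exp(\Delta^{a^2})$ edges. Consider at most $\exp(\Delta^{a^2})$ nonnegative weight functions $\omega$ on its edges, each of total weight $\omega(\mathcal H)\ge\Delta^{3/2}\max\omega$. Then $\mathcal H$ has a matching of weight $(1\pm\Delta^{-a})\omega(\mathcal H)/\Delta$ for each of them.
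\end{theorem}

The proof has five steps.

\begin{enumerate}
\item[Step I.] We prove some general lemmas. One uses stable matchings to make the excesses nonnegative. Another, derived from Theorem \ref{cp}, completes a coloring once the excesses are zero and the parities are right.

\item[Step II.] We show that $L$ is of one of three types: (A) there is a fractional coloring with room to spare at many vertices; (B) $L$ resembles the example in the introduction, with $k$ linear in $n$; (C) the lists are nearly identical on average.

\item[Step III.] We treat type (A) by rounding the fractional coloring.

\item[Step IV.] We treat type (B), using a local search to ensure that no capacity is lost.

\item[Step V.] We treat type (C). Here we create enough excess to correct the parity of every color.
\end{enumerate}

\section{Proof}

The proof uses constants
$$\eps_0\ll\gamma\ll\eps\ll\delta\ll\tau\ll\tau_0\ll\alpha .$$
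Further constants and notation introduced in Steps II--V are local to the step. The constant $\eps_0$ is chosen last.

\bigskip
\noindent
{\bf Step I:} Our first lemma adapts Galvin's argument \cite{Galvin}. Let $F$ be an oriented bipartite subgraph of $G$. Let each vertex rank its arcs, with all out-arcs before all in-arcs, and let $r(e)$ be the number of arcs that precede the arc $e$ at its tail. Suppose that each vertex has a palette $P_v$ and a set $N_v\subseteq P_v$.

The {\em stable matching process} starts from the empty coloring and treats the colors one at a time. For a color $c$, consider the uncolored arcs $x\to v$ with $c\in L(xv)\sm(P_v\cup N_x)$. By the Gale--Shapley theorem they contain a matching such that each of the others is preceded, at one of its ends, by an arc of the matching. We color this matching with $c$. Note that we need not decide whether $c$ belongs to $P_v$ or $N_v$ until its turn comes, and that no color of $N_v$ is used at $v$.

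\begin{lemma}\label{stable}
Let $e_0,\dots,e_{g-1}$ be the in-arcs of $v$, from last to first, and let $x_j$ be the tail of $e_j$. Suppose that
$$r(e_j)+|N_{x_j}|+s\le j+|P_v\sm L(e_j)|\qquad\text{for all } j.$$
Then $\ex(v)\ge\min\{s,\,|P_v|+g-D\}$ at the end of the process.
\end{lemma}

\begin{proof}
Colored in-arcs of $v$ have colors outside $P_v$, so we are done if all are colored. Otherwise let $j$ be least such that $e_j$ is uncolored. Every color of $L(e_j)\sm(P_v\cup N_{x_j})$ is used on an arc preceding $e_j$ at $x_j$ or at $v$. Counting also $e_0,\dots,e_{j-1}$, we obtain
$$|C(v)\sm P_v|\ge j+|L(e_j)\sm P_v|-|N_{x_j}|-r(e_j)\ge D-|P_v|+s,$$
since $|L(e_j)\sm P_v|=D-|P_v|+|P_v\sm L(e_j)|$.
\end{proof}

Next we put Theorem \ref{cp} in a more flexible form. The gadget in the proof is of the kind used for absorbers in clique decompositions, see e.g.\ \cite{BKLOT}.

\begin{lemma}\label{complete}
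Let $N$ be large and let $H$ be a graph of order $N$ with minimum degree at least $(1-\tau_0)N$. Let $P$ be a set of at most $(1+\tau_0)N$ colors, and let $Q_v\subseteq P$ satisfy $|Q_v|=d_H(v)$ for every vertex $v$. Suppose that each color of $P$ lies in an even number, at least $(1-\tau_0)N$, of the sets $Q_v$. Forbid at most $\tau_0N$ colors on each edge, so that each $c\in Q_v$ is forbidden on at most $\tau_0N$ edges at $v$. Then $H$ has a proper edge coloring without forbidden colors in which the set of colors at each vertex $v$ is $Q_v$.
\end{lemma}

\begin{proof}
We can remove a vertex $v$ by matching its edges $vu$ to the colors of $Q_v$, so that the color of $vu$ lies in $Q_u$ and is not forbidden. By Dirac's theorem, we can remove a color $c$ by using it on a perfect matching of $\{v:c\in Q_v\}$ on which it is not forbidden. In both cases we delete the colored edges and update the sets $Q_u$. This preserves the equalities $|Q_u|=d_H(u)$ and the parities, and $O(\tau_0N)$ such operations change the other bounds by $O(\tau_0N)$. Removing first vertices and then colors, we may assume that $|V(H)|=|P|+1$ is divisible by $4$.

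Call the vertices and colors {\em points}. Let $B$ be the graph on the points formed by the non-edges of $H$ and the pairs $vc$ with $c\notin Q_v$. Its maximum degree is $O(\tau_0N)$. A {\em triple} consists of two vertices and a color, and is viewed as a colored edge. We shall find families $\mathcal T^+$ and $\mathcal T^-$ of triples, each covering no pair twice, such that
\begin{itemize}
\item no triple of $\mathcal T^+$ is forbidden or contains a pair from $B$;
\item $\mathcal T^-$ covers exactly the pairs of $B$ and the pairs covered by $\mathcal T^+$;
\item every point is in $O(\sqrt{\tau_0}N)$ triples.
\end{itemize}
Then we apply Theorem \ref{cp} with the precoloring $\mathcal T^-$, keeping on each other edge $uv$ the forbidden colors in $Q_u\cap Q_v$. Replacing $\mathcal T^-$ by $\mathcal T^+$ in the resulting coloring proves the lemma.

In $B$, every color has even degree, and every vertex has equally many vertices and colors as neighbors. Hence $B$ decomposes into closed trails $y_1\dots y_{3r}$ in which exactly every third point is a color. For each trail take new formal points $x_1,\dots,x_{3r}$, where $x_i$ is of the same kind as $y_{i+2}$ and indices are cyclic. Put all $y_iy_{i+1}x_i$ in $\mathcal T^-$ and all $x_{i-1}x_iy_i$ in $\mathcal T^+$. It remains for $\mathcal T^-$ to cover the cycle $x_1\dots x_{3r}$. While this cycle has length more than $3$, take five consecutive points $a_1,\dots,a_5$. Put $a_1a_2a_3$ and $a_3a_4a_5$ in $\mathcal T^-$, put $a_1a_3a_5$ in $\mathcal T^+$, and replace the path by the pair $a_1a_5$. In the next round let $a_1,a_5$ play the roles of $a_2,a_3$. The last triangle goes into $\mathcal T^-$. In this gadget each $x_i$ and each position $y_i$ lies in a bounded number of triples.

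There are $O(\tau_0N^2)$ formal points, and we map them to actual points one at a time. We avoid points that have been chosen $\sqrt{\tau_0}N$ times, and images of points within distance two in the gadget. We also avoid choices that would create a pair of $B$, a pair already used, or a forbidden triple of $\mathcal T^+$. Only $O(\sqrt{\tau_0}N)$ choices are excluded each time, so this is possible.
\end{proof}

\begin{corollary}\label{finish}
Let $G$ be partially colored, with all uncolored edges inside a set $Y$. Let $P$ be a set of at most $D$ colors, and let $P_v\subseteq P$ for $v\in Y$. Suppose that
\begin{itemize}
\item[(i)] each $v\in Y$ has excess $0$ and at least $(1-\tau)n$ uncolored edges;
\item[(ii)] each color of $P$ is open at an even number, at least $(1-\tau)n$, of vertices of $Y$;
\item[(iii)] each open slot has degree at least $(1-\tau)n$.
\end{itemize}
Then the coloring extends to an $L$-coloring of $G$.
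\end{corollary}

\begin{proof}
At each vertex at most $2\tau^{2/3}n$ uncolored edges have a list that misses more than $\tau^{1/3}n$ colors of $P$. Such a list has more than $\tau^{1/3}n$ colors outside $P$, so we can color these edges greedily with colors outside $P$. For each of them we discard, at both ends, an evenly chosen color that is open at both ends. Now apply Lemma \ref{complete} to the uncolored graph and the open slots.
\end{proof}

The last two lemmas of this step are used for coloring a graph star by star.

\begin{lemma}\label{orient}
Let $H$ be a multigraph, and let $s(v)$ be nonnegative integers with $\sum_v s(v)\ge e(H)$ and $|d_H(v)-2s(v)|\le a$ for all $v$. If $e_H(W,\overline W)\ge a\min\{|W|,|\overline W|\}$ for every vertex set $W$, then $H$ has an orientation in which each $v$ has out-degree at most $s(v)$.
\end{lemma}

\begin{proof}
By Hakimi's theorem \cite{Hakimi} it suffices that $e_H(W)\le\sum_{v\in W}s(v)$ for all $W$, that is, $\sum_{v\in W}(d_H(v)-2s(v))\le e_H(W,\overline W)$. The last sum is at most $a|W|$. It is also at most $a|\overline W|$, because the sum over all vertices is nonpositive.
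\end{proof}

\begin{lemma}\label{stars}
Let $E_1,E_2,\dots$ be edge-disjoint stars with specified centers, and let $S_i$ be sets of colors with $|S_i|\ge\max\{|E_i|,s\}$. In each $E_i\times S_i$ let some pairs be forbidden, at most $s/100$ for each edge and for each color. Suppose that for each vertex $u$ and color $c$ there are at most $s/100$ indices $i$ such that $u$ is a leaf of $E_i$ and $c\in S_i$. Then there are injections $E_i\to S_i$ that avoid the forbidden pairs and give distinct colors to edges with a common leaf.
\end{lemma}

\begin{proof}
Choose the injections independently and uniformly. A bad event is the use of a given forbidden pair, or of a given color on two given edges with a common leaf. Its {\em objects} are the edges and the pairs $(i,c)$ that it involves, so it has at most four. The bad events with a given object of the $i$th star have total probability at most
$$\frac{s}{100|S_i|}+|S_i|\cdot\frac{s}{100}\cdot\frac1{|S_i|s}\le\frac1{50}.$$
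The lopsided local lemma for random permutations \cite{ES,HS} says that all bad events can be avoided if, for each of them, the events sharing an object with it have total probability at most $1/4$. This holds here.
\end{proof}

\bigskip
\noindent
{\bf Step II:} A {\em fractional coloring} gives nonnegative weights $x(e,c)$ to the pairs with $c\in L(e)$, with total weight $1$ on each edge. The {\em load} of a slot $(v,c)$ is $\sum_{e\ni v}x(e,c)$.

\begin{lemma}\label{types}
At least one of the following holds.
\begin{itemize}
\item[(A)] There is a fractional coloring with weights $(1\pm0.01)/n$ in which each slot $(v,c)$ has load
$$1-\Gamma(v)-(1\pm0.1)(1-p_c(v))+O(\eps_0).$$
Here $0\le\Gamma(v)\le\frac1n\sum_c\min\{p_c(v),1-p_c(v)\}$, and $\Gamma(v)\ge\gamma$ for at least $\gamma n$ vertices.

\item[(B)] There are a partition $V=X\cup Y$ with $|X|\le\eps n$ even, an integer $k\ge\delta n/4$, a set $P$ of colors with $D-\eps n\le|P|+2k\le D$, and sets $P_v,S_v$ for $v\in Y$, such that
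\begin{itemize}
\item[(i)] $P_v\subseteq P$, $|P\sm P_v|\le\eps n$, $S_v\cap P=\emptyset$, $|S_v|=k$, and $p_c(v)\ge1-\eps$ for $c\in P_v\cup S_v$;
\item[(ii)] each color of $P$ lies in at least $(1-\eps)n$ of the sets $P_v$;
\item[(iii)] each color $c\in\bigcup_v S_v$ lies in at most $\eps n$ of the sets $S_v$, and $e(G_c)\le\eps n^2$;
\item[(iv)] at each $v\in Y$, all but $\eps n$ of the edges $uv$ inside $Y$ satisfy
$$|(P\cup S_u\cup S_v)\sm L(uv)|+|S_u\cap S_v|\le\eps n.$$
\end{itemize}

\item[(C)] At least $(1-\delta)n$ colors $c$ satisfy $e(G_c)\ge(1/2-\delta)n^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a color $c$, write $p_v=p_c(v)$, and let $\bar p$ be the mean of the $p_v$. For $uv\in E(G_c)$ put
$$\xi'_c(uv)=(1-p_u)(1-p_v),\qquad \xi''_c(uv)=1+\bar p-p_u-p_v,\qquad \xi_c=\xi'_c+\xi''_c .$$
Let $g'_c(v)$, $g''_c(v)$ and $g_c(v)$ be the sums of these functions over the edges of $G_c$ at $v$, divided by $n$. The sum of $p_u/n$ over the neighbors $u$ of $v$ in $G_c$ lies between $\bar p-(1-p_v)$ and $\min\{p_v,\bar p\}$. Hence
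$$0\le p_v(1+\bar p-p_v)-\min\{p_v,\bar p\}\le g''_c(v)\le2(1-p_v),$$
where the second expression equals $p_v(\bar p-p_v)$ if $p_v\le\bar p$, and $(p_v-\bar p)(1-p_v)$ otherwise. As $-1\le\xi_c\le3$, we get $0\le g_c(v)\le3\min\{p_v,1-p_v\}$.

Let $\bar\xi(e)$ be the mean of $\xi_c(e)$ over $c\in L(e)$, and define
$$x(e,c)=\frac1D\Big(1+\frac{\xi_c(e)-\bar\xi(e)}{1000}\Big),\qquad\Gamma(v)=\frac1{1000n}\sum_cg_c(v).$$
The sum of $\bar\xi(e)/1000$ over all edges at $v$ is $n^2\Gamma(v)/D$, and at most $(1-p_c(v))n$ of these edges lie outside $G_c$. This gives the formula for the loads. So either (A) holds, or $\sum_v\Gamma(v)\le2\gamma n$. We assume the latter, so that
\begin{equation}\label{small}
\sum_{c,v}g_c(v)=O(\gamma n^2).
\end{equation}

Let $\gamma\ll\eta\ll\eps$, $F_c=\{v:p_c(v)\ge1-\eta\}$ and $f_c=|F_c|/n$. Let $b_c$ be the number of edges of $G_c$ that avoid $F_c$. Since $\sum_vg'_c(v)\ge2\eta^2b_c/n$, we have $\sum_cb_c\le\eta n^3$. If $b_c<\eta n^2$, then $G_c$ differs in $O(\eta n^2)$ edges from the graph of all pairs meeting $F_c$, and therefore
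$$\sum_vg''_c(v)=n\bar p(1+\bar p)-2\sum_vp_v^2=\big(f_c^2(1-f_c)^2+O(\eta)\big)n.$$
Let $P$ consist of the colors with $f_c>1-\eps^4$, and $S$ of those with $f_c<\eps^4$ and $b_c<\eta n^2$. Every other color contributes at least $\eta^3n$ to \eqref{small}, so there are at most $\eta n$ of them. If $|P|\ge(1-\delta)n$, then (C) holds. We thus assume that $k_0=(D-|P|)/2\ge\delta n/3$.

Let $P_v=\{c\in P:v\in F_c\}$ and $S_v=\{c\in S:v\in F_c\}$, and put $L(uv)=\emptyset$ for non-edges. Each vertex lies in at most $2n$ sets $F_c$, so the estimates above give
\begin{equation}\label{close}
\sum_{u\ne v}\big(|L(uv)\triangle(P\cup S_u\cup S_v)|+|S_u\cap S_v|\big)=O(\eps^4n^3).
\end{equation}
Hence the numbers $\sigma_v=|S_v|-k_0$ satisfy $\sum_{u\neq v}|\sigma_u+\sigma_v|=O(\eps^4n^3)$. Averaging the identity $2\sigma_u=(\sigma_u+\sigma_v)+(\sigma_u+\sigma_w)-(\sigma_v+\sigma_w)$ yields $\sum_u|\sigma_u|=O(\eps^4n^2)$.

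Put $k=\lfloor k_0-\eps n/4\rfloor$. Let $X$ consist of the vertices $v$ with $|S_v|<k$ or $|P\sm P_v|>\eps n$, and those occurring in more than $\eps n$ terms of \eqref{close} that exceed $\eps n$. Then $|X|=O(\eps^2n)$. Add a vertex to $X$ if its size is odd, and trim $S_v$ to size $k$ for $v\notin X$. Now (B) holds.
\end{proof}

\bigskip
\noindent
{\bf Step III:} In type (A), the vertices with large $\Gamma$ can pass some of their room on to every vertex whose lists are not nearly identical. The remaining vertices have no room at all, and for them we use Lemma \ref{stable}.

\begin{lemma}\label{typeA}
If {\rm(A)} holds, then $G$ has an $L$-coloring.
\end{lemma}

\begin{proof}
Let $\eps_0\ll\zeta\ll\sigma\ll\eta\ll\rho\ll1/K\ll\gamma$ with $K$ an integer. Fix a set $U$ of even size between $\gamma n/2$ and $\gamma n$ on which $\Gamma\ge\gamma$. Let $P_v=\{c:p_c(v)\ge1-\eta\}$ and $k_v=D-|P_v|$, and note that $|P_v|\le(1+2\eta)n$. By the pigeonhole principle there is $\beta=\sigma^j$ with $1\le j\le\lceil1/\sigma\rceil$ such that
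$$T'=\{v:\sigma\beta n<k_v\le\beta n\}$$
has at most $\sigma n$ elements. Let $T=\{v:k_v\le\beta n\}$ and $\theta=\sigma\beta/\eta$. For $v\in T$ the bound in (A) gives $\Gamma(v)=O(\eta)$, so $T\cap U=\emptyset$.

\medskip
\noindent
{\em A precoloring.} We split $V\sm U$ into halves and build an oriented graph $F$ between them, level by level. Each level $i$ with $0\le i<\sigma\beta n$ consists of two perfect matchings, one in each direction. Each level $i$ with $\sigma\beta n\le i<\beta n$ consists of one arc into each vertex of $T'$, with distinct and evenly chosen tails. Rank out-arcs by increasing level and in-arcs by decreasing level. Run the stable matching process with all $N_v$ empty. Lemma \ref{stable} with $s=0$ gives
\begin{equation}\label{nonneg}
\ex(v)\ge0\qquad\text{for all } v\in T.
\end{equation}

Call a color {\em heavy} if it is now used on more than $\eta n$ edges. Since $e(F)=O(\sigma\beta n^2)$, there are $O(\theta n)$ heavy colors. We use each of them greedily on edges joining vertices of $T$ at which it is open, until it is open at no more than $2\eta n$ vertices of $T$. Now each vertex of $T'$ has $O(\beta n)$ colored edges, each other vertex has $O(\theta n)$, and the vertices of $U$ have none.

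\medskip
\noindent
{\em Adjusting the weights.} On every edge $vu$ with $v\notin T\cup U$ and $u\in U$, multiply the weights by $1-\eta\beta$. Spread the lost weight uniformly over $L(vu)\sm P_v$, which has more than $\beta n$ elements. For such $v$, the load of $(v,c)$ drops by at least $\gamma\eta\beta/3$ if $c\in P_v$, and it remains below $1-\eta/2$ otherwise. The loads in $U$ grow by at most $\eta$.

Next we make the following independent random choices.
\begin{itemize}
\item Each edge $vu$ with $v\in T$, $u\in U$ and $|P_v\sm L(vu)|\le\sqrt\eta\,n$ is put in a graph $H$ with probability $\rho n/|U|$. The last condition excludes at most $2\sqrt\eta\,n$ edges at $v$.
\item Each color is put in one of $K$ classes, and each $u\in U$ picks two distinct classes, all uniformly. The slots at $u$ in these two classes are {\em held}.
\item Each slot is declared {\em spare} with probability $\zeta$.
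\end{itemize}
We fix an outcome in which all counts used below are within $o(n)$ of their expectations, and all sums of weights are within $o(1)$. Delete the weights on colored edges and on $H$, and all weights that involve a used, held or spare slot. Then rescale so that each uncolored edge outside $H$ has total weight $1$.

For an edge disjoint from $U\cup T'$ the scaling factor is $1+O(\theta)$. For an edge meeting $T'$ the error $O(\theta)$ becomes $O(\beta)$. For an edge with one end in $U$ there is a further factor $(1-2/K)^{-1}$; in the load of a slot outside $U$ this factor cancels, up to $o(1)$, the loss due to held slots. For an edge inside $U$ the factor is $1+O(1/K)$. Thus loads grow by $O(1/K)$ in $U$, by $O(\beta)$ in $T'$, and by $O(\theta+\sigma\beta)$ elsewhere, which is much less than $\gamma\eta\beta$. Also, deleting $H$ lowers the load of $(v,c)$ by $(1\pm0.015)\rho$ whenever $v\in T$ and $c\in P_v$. We conclude that all weights are at most $2/n$ and all loads are at most $1$. Moreover, an open slot at a vertex of $T$ has load $1-(1\pm0.02)\rho$, unless it is spare or its color is heavy.

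\medskip
\noindent
{\em Rounding.} Form a hypergraph by including $\{uv,(u,c),(v,c)\}$ with probability $nx(uv,c)/2$. Its codegrees are at most $1$, and with high probability its degrees are at most $\Delta=n/2+n^{2/3}$. We consider the following sets of slots: all slots at a vertex; the open slots at $v\in T$ in one class; and the open slots of one color at the $H$-neighbors of $u\in U$. For each such set of total load at least $n^{0.9}$, we weight a hyperedge by its number of slots in the set. Theorem \ref{egj} yields an extension of our coloring that uses, in each of these sets, a number of new slots within $o(n)$ of its total load.

In particular, each vertex has $o(n)$ uncolored edges outside $H$. We color them greedily using spare slots that are not held; each edge has at least $\zeta^2n/2$ such colors. Now only $H$ is uncolored and all held slots are unused. Furthermore,
\begin{itemize}
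\item each $v\in T$ has $(1\pm0.05)\rho n/K$ open slots in each class;
\item for $u\in U$, each color is open at $O(\rho\, d_H(u)+\eta n)=O(\rho^2n/\gamma)$ of the $H$-neighbors of $u$.
\end{itemize}

\medskip
\noindent
{\em Coloring $H$.} Fix $v\in T$. Form a multigraph on the classes in which each edge $vu$ of $H$ joins the two classes picked by $u$. All multiplicities are $(1\pm0.01)\rho n/\binom K2$. By \eqref{nonneg} and Lemma \ref{orient} with $a=\rho n/(2K)$, we can assign each edge $vu$ to one of its two classes, so that no class receives more edges than it has open slots at $v$. This splits $H$ into stars, one for each $v\in T$ and each class. Apply Lemma \ref{stars} with $s=\rho n/(2K)$ to these stars and their open colors, forbidding the pairs $(e,c)$ with $c\notin L(e)$. This completes the coloring.
\end{proof}

\bigskip
\noindent
{\bf Step IV:} Suppose that (B) holds. Put $P_v=S_v=\emptyset$ for $v\in X$, and call the colors of $\bigcup_vS_v$ {\em star colors}. The {\em capacity} of a partial coloring $\varphi$ is
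$$\kappa(\varphi)=|\varphi|+\sum_v|S_v\sm C(v)|+\sum_{c\in P}\lfloor o_c/2\rfloor,$$
where $|\varphi|$ is the number of colored edges and $o_c$ is the number of vertices at which $c$ is open.

\begin{lemma}\label{capacity}
There is a partial coloring of capacity at least $e(G)$ in which all edges meeting $X$ are colored, each vertex of $Y$ has $O(\eps n)$ colored edges, and each color of $P$ and each star color is used $O(\sqrt\eps\,n)$ times.
\end{lemma}

\begin{proof}
Fix $Y_1\subseteq Y$ of size $\lceil2\eps n\rceil$. Call a color {\em extra} for an edge $uv$ if it lies in $L(uv)$ but not in $S_u\cup S_v\cup(P_u\cap P_v)$. Call a partial coloring {\em admissible} if it uses only extra colors, uses each star color at most $\sqrt\eps\,n$ times, and colors no edge from $X$ to $X\cup Y_1$. Let $h(v)$ be the number of colored edges from $v$ to $Y$. Put $a_v=3\eps n$ for $v\in Y$ and $a_v=D-k$ for $v\in X$. We choose an admissible $\varphi$ that maximizes
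$$\Psi=\kappa-\sum_v\pi_v,\qquad\text{where }\pi_v=n^{-3}\exp\big((h(v)-a_v)/\sqrt n\big).$$
As $0\le\kappa\le n^2$, comparison with the empty coloring gives $h(v)\le a_v+6\sqrt n\log n$ for all $v$.

Suppose that $\kappa(\varphi)<e(G)$. There is a perfect matching $M$ of uncolored edges that matches $X$ into $Y\sm Y_1$ and has at most $\sqrt\eps\,n$ edges in $G_c$ for each star color $c$. Indeed, match $X$ greedily and pair the other vertices at random. With high probability, $O(\eps n)$ pairs lie in each such $G_c$, and $O(\eps n)$ pairs are not uncolored edges of $G$. Each pair of the latter kind can be removed by exchanging partners with another pair.

For $uv\in M$ choose a set $R(uv)$ of exactly $D-|S_u|-|S_v|-|P_u\cap P_v|$ extra colors. This number is at most $3\eps n$ if $u,v\in Y$, and it equals $D-k$ otherwise. Let $\varphi_c$ be obtained from $\varphi$ by replacing the color class of $c$ with $M_c=\{e\in M:c\in R(e)\}$. Each $\varphi_c$ is admissible.

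The capacity of an admissible coloring is $k|Y|$ plus a sum of terms that each depend on one color class. In $\varphi_c$ the term of $c$ is at least $|M_c|+|\{uv\in M:c\in P_u\cap P_v\}|$. Therefore
$$\sum_c\big(\kappa(\varphi_c)-\kappa(\varphi)\big)\ge D|M|-\kappa(\varphi)\ge1.$$
On passing from $\varphi$ to $\varphi_c$, the number $h(v)$ changes by at most $1$. It changes for at most $2n$ colors, and the changes add up to at most $a_v-h(v)$. Put $y=(a_v-h(v))/\sqrt n$. Since $e^t\le1+t+t^2$ for $|t|\le1$, the changes in $\pi_v$ add up to at most
$$\pi_v(y+2)=n^{-3}e^{-y}(y+2)\le3n^{-3}.$$
Hence $\Psi(\varphi_c)>\Psi(\varphi)$ for some $c$, a contradiction. Thus $\kappa(\varphi)\ge e(G)$.

It remains to color the other edges at $X$. Let $z\in X$, let $zv$ be uncolored, and let $c\in L(zv)\sm C(z)$. We may color $zv$ with $c$ and uncolor the edge of color $c$ at $v$, if there is one. This move does not decrease the capacity.

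We first apply the move to each edge $zv$ inside $X$, with a color not used at $v$ on an edge inside $X$. Such a color exists since $|C(z)|\le D-k/2$ during this stage. Next we apply it to each uncolored edge $zv$ with $v\in Y\sm Y_1$, with a color not used on an edge from $v$ to $X$. Such a color exists since $z$ has at least $|X|$ uncolored edges to $Y_1$. Finally, Theorem \ref{galvin}(ii) gives a proper coloring of the edges between $X$ and $Y_1$ from the lists $L(zv)\sm C(z)$, and we install it by the same move. The last two stages uncolor only edges inside $Y$.

A color of $P$ is extra only on edges meeting one of at most $\eps n$ vertices, so the bounds in the lemma hold.
\end{proof}

\begin{lemma}\label{typeB}
If {\rm(B)} holds, then $G$ has an $L$-coloring.
\end{lemma}

\begin{proof}
Start from the coloring of Lemma \ref{capacity}. Greedily color the uncolored edges $uv$ that violate the inequality in (B)(iv), choosing colors outside $S_u\cap S_v$ evenly. For each $c\in P$ with $o_c$ odd, discard $c$ at an evenly chosen vertex. Neither operation decreases the capacity. Let $G'$ be the graph of uncolored edges on $Y$, let $q(v)$ be the number of open slots at $v$, and let $s(v)=|S_v\sm C(v)|$. Then
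\begin{equation}\label{count}
d_{G'}(v)-q(v)=2k+O(\eps n),\quad s(v)=k+O(\eps n),\quad \sum_v\big(s(v)+q(v)/2\big)\ge e(G').
\end{equation}

Let $H_0$ be a random subgraph of $G'$ of density $\sqrt\eps$. With high probability its degrees are $(\sqrt\eps+O(\eps))n$, and $e_{H_0}(W,Y\sm W)\ge\sqrt\eps\,n|W|/4$ whenever $|W|\le|Y|/2$. The numbers
$$b_v=2k+q(v)-d_{G'-H_0}(v)=(\sqrt\eps+O(\eps))n$$
have an even sum, so they are the degrees of a loopless multigraph on $Y$. Take $2k$ new {\em dummy} colors, and color the edges of this multigraph with them properly and evenly. Let $Q_v$ consist of the colors open at $v$ and the dummy colors missing at $v$ in the multigraph. Then $|Q_v|=d_{G'-H_0}(v)$, and each color lies in an even number of the sets $Q_v$. Apply Lemma \ref{complete} to $G'-H_0$, forbidding on each edge $e$ the colors of $P\sm L(e)$.

Let $H$ consist of $H_0$ and the edges that received dummy colors. By \eqref{count} we have $d_H(v)=2s(v)+O(\eps n)$ and $e(H)\le\sum_vs(v)$. So Lemma \ref{orient} orients $H$ with out-degrees at most $s(v)$. We apply Lemma \ref{stars} with $s=k/2$ to the out-stars and the sets $S_v\sm C(v)$, forbidding $c$ on the arc $v\to u$ if $c\notin L(vu)$ or $c\in S_u\cup C(u)$. By (B) and Lemma \ref{capacity}, all the numbers that must be at most $s/100$ are $O(\sqrt\eps\,n)$. This completes the coloring.
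\end{proof}

\bigskip
\noindent
{\bf Step V:} Suppose that (C) holds, and let
$$\delta\ll\eps_1\ll\eps_2\ll\dots\ll\eps_7\ll\tau .$$
Put $k=\lceil\eps_1n\rceil$, and fix a set $P$ of $D-k$ of the colors in (C). We call them {\em standard}. Each standard color $c$ has $p_c(v)<1-\eps_1$ at no more than $\eps_1^3n$ vertices. Let $X$ be the set of vertices where this happens for more than $\eps_1n$ standard colors. Then $|X|\le\eps_1^2n$.

A slot is {\em high} if its degree is at least $(1-\eps_2)n$. A vertex is {\em tight} if it has at least $(1-\eps_2)n$ high slots, and {\em loose} otherwise. All loose vertices lie in $X$. A slot with a tight vertex and a standard color is {\em weak} if its degree is at most $\eps_4n$, and {\em medium} if it is neither weak nor high. Each vertex has at most $2\eps_2n/\eps_4$ medium slots. Let $M_v$ be the set of colors that are weak at $v$; it is empty if $v$ is loose.

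We give each vertex a weight $w_v$ that measures its irregularity. For each color, mark all its weak slots in $X$ and two of its weak slots outside $X$ (all of them, if there are fewer). Let $J_v\subseteq M_v$ be the set of colors marked at $v$, and put $I=\sum_v|J_v|$. For tight $v$ let $w_v=|J_v|$. For loose $v$ let $w_v=\lfloor\mu_v/4\rfloor$, where $\mu_v$ is the average number of standard colors missing from a list at $v$. At least $\eps_2n/2$ standard slots at a loose vertex are not high, so $\mu_v\ge\eps_2^2n/3$.

Declare each edge {\em blue} with probability $\eps_4$. We may assume that each vertex has at most $2\eps_4n$ blue edges, and that for each medium slot $(v,c)$ at least $\eps_4^2n/2$ blue edges at $v$ lie in $G_c$. To {\em cover the medium slots} means the following: while there is an open medium slot $(v,c)$, use $c$ on a blue edge $vu$ such that $u\notin X$ and $(u,c)$ is open, choosing $u$ evenly. We shall do this when each vertex concerned has $O(\eps_1n)$ colored blue edges, and each color concerned is open at all but $O(\eps_1n)$ vertices. There are then always $\eps_4^2n/4$ choices for $u$, and each vertex outside $X$ gains $O(\eps_1n)$ colored edges. The operation changes neither the excesses nor the parity of the number of open slots of any color.

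We distinguish two cases, according to whether nearly all the weight lies on one vertex.

\begin{lemma}\label{typeC1}
If $\sum_{v\ne z}w_v\le\eps_6n$ for some vertex $z$, then $G$ has an $L$-coloring.
\end{lemma}

\begin{proof}
Remove from $P$ the colors that are weak at a vertex other than $z$, and those with $p_c(v)<1-\sqrt{\eps_6}$ at a loose vertex $v\ne z$. After removing one more if necessary, we have a set $P'$ of $D-2m$ colors with $m=O(\sqrt{\eps_6}\,n)$. Every $v\ne z$ satisfies
\begin{equation}\label{mass}
\sum_{c\notin P'}d_c(v)=O(\sqrt{\eps_6}\,n^2).
\end{equation}

Color edges at $z$ with colors of $P'$ as long as possible, and let $J$ be the set of unused colors of $P'$. There remain $2m+|J|$ edges at $z$. Their lists avoid $J$, so each has at least $2m+|J|$ colors outside $P'$. Put $t=\min\{|J|,\lceil\sqrt{\eps_7}\,n\rceil\}$. We color $|J|-t$ of these edges $zy$ in turn, each with a uniformly random color $c\in L(zy)\sm(P'\cup C(z))$ satisfying $d_c(y)\le\eps_7n$. By \eqref{mass} there are always at least $\sqrt{\eps_7}\,n/2$ choices.

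Call an edge of $G-z$ {\em clean} if it is not blue, its list has at most $\eps_7n$ colors outside $P'$, and none of these is now used at one of its ends. By \eqref{mass}, the second condition fails for at most $\eps_7n$ edges at a vertex $v$. The color of $zv$ spoils at most $\eps_7n$ more. Each remaining edge $vu$ is spoiled by the color of $zu$ with conditional probability at most $2\sqrt{\eps_7}$. So we may assume that all but $O(\sqrt{\eps_7}\,n)$ edges at each $v\ne z$ are clean.

Split $V$ into halves so that the $2m+t$ uncolored edges at $z$ go between them. By choosing perfect matchings one at a time, we find a $2m$-regular bipartite graph between the halves that consists of $2m$ of these edges and of clean edges. Rank it as in the last sentence of Theorem \ref{galvin}. Add the other $t$ edges at $z$, ranking them first at $z$ and last at their other ends. An edge at $z$ is now preceded by fewer than $2m+t$ edges, and any other edge by fewer than $2m$. By Theorem \ref{galvin}(i) we can color all these edges with colors outside $P'$.

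All edges at $z$ are now colored. Exactly $|J|$ vertices of $V-z$ have $2m+1$ edges with colors outside $P'$, and the rest have $2m$. Give each vertex of $V-z$ the palette $P'$, and discard distinct colors of $J$ at these $|J|$ vertices. Then all excesses in $V-z$ are $0$, and each color of $P'$ is open at exactly $n-2$ vertices. Cover the medium slots and apply Corollary \ref{finish}.
\end{proof}

In the other case we need to complete the loose vertices.

\begin{lemma}\label{loose}
Let $z$ be loose. Suppose that $z$, and the other end of each uncolored edge at $z$, have $O(\eps_1n)$ colored edges. Then the uncolored edges at $z$ can be colored, avoiding any given set of $O(\eps_1n)$ colors, so that at least $w_z$ of them get nonstandard colors.
\end{lemma}

\begin{proof}
Each of these edges has $n-O(\eps_1n)$ available colors. If Hall's condition fails, then there are $n-O(\eps_1n)$ edges whose available colors form a set of size less than $n$. The sum of $n-d_c(z)$ over this set is $O(\eps_1n^2)$. Hence $z$ has at least $(1-\eps_2)n$ high slots, a contradiction.

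At least $\mu_z/2$ lists at $z$ miss at least $\mu_z/2$ standard colors, and so contain that many nonstandard colors. We can therefore match $w_z$ edges greedily to available nonstandard colors. Augmenting paths turn this into a matching of all the edges that still uses these colors.
\end{proof}

\begin{lemma}\label{typeC2}
If $\sum_{v\ne z}w_v>\eps_6n$ for every vertex $z$, then $G$ has an $L$-coloring.
\end{lemma}

\begin{proof}
A color with a weak slot may end up open at an odd number of vertices, and it costs one unit of excess to correct this. On the other hand, a color that is weak at $x$ is absent from most lists at $x$, and Lemma \ref{stable} turns this into one unit of excess at a neighbor of $x$. We show that the supply meets the demand.

\medskip
\noindent
{\em Switches and good arcs.} Let $V'$ consist of the tight vertices and, if their number is odd, one loose vertex $z^*$. Split $V'$ into halves. A {\em singleton} is a color $c$ with exactly one weak slot $(x,c)$, and a {\em switch} for $c$ is a non-blue edge of $G_c$ at $x$ inside $V'$. Let $I_1$ be the number of singletons and $I_2=I-I_1$. Choose a maximal family of distinct switches for distinct singletons, subject to having at most $\eps_5n$ in all and at most $\eps_1n$ at $z^*$. Let $\nu$ be its size. An edge inside $V'$ is {\em free} if it is neither blue nor a chosen switch. For $x\in V'$ put
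$$\lambda(x,v)=|J_x\cap(L(xv)\cup M_v)|,\qquad\omega_x=\frac1n\sum_{xv\text{ free}}\lambda(x,v),\qquad\omega=\sum_x\omega_x.$$
Each color of $J_x$ contributes at most $2\eps_4$ to $\omega_x$, and a singleton at most $\eps_4$. If $\nu<\eps_5n/2$, then by maximality a singleton without a chosen switch contributes only through the edge $xz^*$, and only if $\nu\ge\eps_1n-1$. Such singletons then contribute at most $1$ in total. In all cases it follows that
\begin{equation}\label{omega}
\omega\le2\eps_4(I_2+\nu/\eps_5).
\end{equation}

Define
$$t_x=|J_x|-\lfloor\omega_x/\sqrt{\eps_4}\rfloor\ge(1-2\sqrt{\eps_4})|J_x|,\qquad t'_x=\min\{t_x,\lceil\eps_3n\rceil\}.$$
By an arc we now mean an orientation of a free edge between the halves. An arc $x\to v$ is {\em good} if $\lambda(x,v)\le|J_x|-t_x$. In that case
\begin{equation}\label{good}
|(P\sm M_v)\sm L(xv)|\ge t_x.
\end{equation}
At most $\sqrt{\eps_4}\,n$ arcs leaving any vertex are not good. Call $v$ {\em bad} if more than $n/100$ arcs entering it are not good. The number $b$ of bad vertices is at most $100\min\{\omega,\sqrt{\eps_4}\,n\}$. Note that the tail $x$ of an arc that is not good has $t_x\ge1$.

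Call an arc $x\to v$ {\em usable} if $v$ is not bad and the arc is good, or if $v$ is bad, $x\notin X$ and $t_x\le100$. We have $\sum_{x\notin X}t_x\le2n$. Hence each vertex of $V'$ has usable arcs to and from all but $n/30$ vertices of the other half, even if $O(\eps_5n)$ of its edges are deleted.

\medskip
\noindent
{\em The graph $F$.} We choose arcs on distinct edges and give them integer levels as follows.
\begin{itemize}
\item[(a)] Each bad vertex receives $100$ arcs from vertices $x\notin X$ with $t_x\ge1$, all $100b$ tails being distinct. Such an arc has level $-t'_x$.
\item[(b)] For $0\le i<2k$, level $i$ consists of two perfect matchings of usable arcs, one in each direction.
\item[(c)] For $2k\le i<\eps_5n$, level $i$ consists of one usable arc into each tight vertex of $X$, with distinct tails outside $X$.
\item[(d)] For each $i<0$ and each half, let $Q$ be the set of vertices $x$ in that half that have $t'_x\ge-i$ and no out-arc of level $i$ from (a). If $|Q|\le n/4$, we greedily choose usable arcs from all vertices of $Q$ to distinct vertices outside $X$ that are not bad. There are always $n/5$ choices, and we prefer a head that has not yet received an arc in (d). If $|Q|>n/4$, we take a perfect matching of usable arcs and keep those that go from $Q$ to vertices that are not bad. The chosen arcs have level $i$.
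\end{itemize}
The case $|Q|>n/4$ occurs at most $10$ times. So if $s_v$ is the number of arcs from (d) that enter $v$, then $\sum_vs_v\ge\sum_xt'_x-110b$. Tight vertices of $X$ have degree at most $2\eps_5n$ in $F$, and all other vertices have degree $O(\eps_1n)$. Each $x$ has at most one out-arc of each level, and none of level below $-t'_x$. We rank out-arcs by increasing level and in-arcs by decreasing level.

Give each $v\in V$ the palette $P_v=(P\sm M_v)\cup N_v$ and run the stable matching process. The sets $N_v$ are built during the process. When a nonstandard color $c$ is treated, we check whether the uncolored arcs of $F$ in $G_c$ contain a matching of size $n/10$. If they do not, we add $c$ to each set $N_v$ for which $(v,c)$ is high and $|N_v|<t_v-t'_v$. If they do, then $c$ enters no palette and is used on at least $n/20$ arcs, so this happens for $O(\eps_1n)$ colors. A tight vertex $v$ has at least $|M_v|-\eps_2n$ high slots with nonstandard colors. Hence in the end $|N_v|=t_v-t'_v$ for all $v\in V'$. We call the slots $(v,c)$ with $c\in N_v$ {\em reserved}. They occur only at tight vertices of $X$, and their colors are used on fewer than $n/10$ arcs.

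We verify the hypothesis of Lemma \ref{stable} for $v\in V'$ with $s=s_v$. An arc $e$ of level $i$ with tail $x$ satisfies $r(e)+|N_x|\le t_x+i$. If $v$ is not bad, then its in-arc of level $i$ is $e_j$ for some $j\ge s_v+i$, and we use \eqref{good}. If $v$ is bad, then $s_v=0$ and the arcs from (a) have $r(e)+|N_x|=0$, while the in-arc of level $i\ge0$ is $e_{100+i}$ and has $t_x\le100$. Finally, $D-|P_v|\le\eps_5n$ for tight $v\in X$, and $D-|P_v|\le2k$ for the other vertices. By (b) and (c) we conclude that $\ex(v)\ge s_v$ for all $v\in V'$. From \eqref{omega} we obtain
\begin{equation}\label{supply}
\sum_v(s_v+|N_v|)\ge I-\omega/\sqrt{\eps_4}-110b\ge I-\eps_5(I_2+\nu).
\end{equation}

Call a standard color {\em odd} if it is open at an odd number of vertices. So far a standard color has been used only on arcs entering vertices where it is weak. For each chosen switch whose color is still unused, we use that color on the switch. Then none of these $\nu$ singletons is odd, and neither is any color without weak slots. So at most $I_1-\nu+I_2/2$ colors are odd.

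\medskip
\noindent
{\em Two invariants.} Add to $X$ the at most $2\eps_5/\eps_1$ vertices that lie in more than $\eps_1n$ chosen switches, leaving the weights unchanged. Each vertex of $X$ now has $O(\eps_5n)$ colored edges. Each vertex outside $X$ has $O(\eps_1n)$, and this will remain so until the final application of Corollary \ref{finish}. Define
\begin{align*}
S&=\sum_{v\notin X}\ex(v)+(\text{number of open reserved slots}),\\
\Sigma&=S+\sum_{v\in X\cap V'}\ex(v)-(\text{number of odd colors}).
\end{align*}
We shall color all edges meeting $X$ while maintaining
\begin{equation}\label{inv}
\Sigma\ge0\qquad\text{and}\qquad S\ge W-O(\eps_5)(I+n),
\end{equation}
where $W$ is the total weight of the tight vertices and of the loose vertices completed so far. Both hold initially by \eqref{supply}, since $\sum_{v\in X}s_v=O(\eps_5n)$.

We first explain why the second inequality will persist. Each loose vertex $z$ will be completed by Lemma \ref{loose} after its edges inside $X$ have been colored, and this adds at least $w_z$ to $S$. The number $S$ decreases only when a reserved slot is used on an edge inside $X$ or is discarded. The first happens at most $|X|$ times at a vertex $z$, and only if $|J_z|\ge\eps_3n$. The second will happen $O(\eps_5n)$ times at $z$, and only if $|J_z|\ge n/2$. So the total decrease is $O(\eps_5I)$.

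As for $\Sigma$, suppose that we color an edge inside $V'$ with $c$. Each end whose palette does not contain $c$ gains one unit of excess. If $c$ is standard, its parity changes only if there is exactly one such end. Thus $\Sigma$ does not decrease unless $c$ is reserved at both ends. Discarding an odd color at a vertex of $V'$ leaves $\Sigma$ unchanged, and any other discard there lowers it by $2$.

\medskip
\noindent
{\em Coloring the edges at $X$.} We begin with the vertices $z\notin V'$. For each of them we color its edges inside $X$ greedily, apply Lemma \ref{loose}, and empty its palette. Let $u_z$ be the number of standard colors not used at $z$. A change of parity is caused either by one of these unused colors or by an edge that uses a weak slot, and the latter also creates a unit of excess. There are $u_z+k$ edges at $z$ with nonstandard colors. Each adds $1$ to $\Sigma$ if it leaves $X$, and subtracts at most $1$ otherwise. So in total $\Sigma$ changes by at least $\sum_z(k-2|X|)\ge0$.

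Next we color the remaining edges inside $X$ greedily. If $I<3n/2$, two sets $N_v$ share fewer than $3n/4$ colors, so we can avoid colors that are reserved at both ends. If $I\ge3n/2$, the second inequality in \eqref{inv} gives $S\ge n$, which implies the first. Then we cover the medium slots. After that, for each tight $z\in X$, we greedily color the $O(\eps_2n)$ edges at $z$ whose lists miss more than $n/10$ colors of $P_z$.

We now treat the vertices $z\in X\cap V'$ in turn, starting with $z^*$ if it exists. Since $|P_z|\le D$, we have $\ex(z)\le|C(z)|$, which is $O(\eps_5n)$ in general and $O(\eps_1n)$ for $z^*$. We discard open slots at $z$ until its excess is $0$. We take an odd color if possible, otherwise another standard color, and a reserved color only as a last resort. If no odd color is open at $z$, then at most $|M_z|+O(\eps_5n)$ colors are odd. The hypothesis of the lemma gives $W\ge|M_z|+(\eps_6-\eps_1)n$, and $W\ge I$, so $S\ge|M_z|+\eps_6n/2$. Hence $\Sigma\ge0$ after every discard.

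If $z=z^*$, we apply Lemma \ref{loose}, avoiding the discarded colors, and then discard all remaining open slots at $z$. Their number equals the number of new edges with nonstandard colors, and each such edge adds $2$ to $\Sigma$. So $\Sigma$ does not decrease.

If $z$ is tight, it has equally many uncolored edges and open slots, namely $n-O(\eps_5n)$. Each of these edges can take all but $n/10+O(\eps_1n)$ of the open colors. Each open slot at $z$ is high, and its color is used at no more than $n/5+O(\eps_1n)$ vertices. So there is a perfect matching between the edges and the open colors, and we color accordingly.

\medskip
\noindent
{\em Correcting the parities.} All uncolored edges and open slots now lie in $Y=V\sm X$, and all open slots are high. Each vertex of $Y$ has excess $O(\eps_1n)$. All but $O(\eps_1n)$ standard colors are open at each vertex of $Y$, and each standard color is open at all but $O(\eps_1n)$ vertices. Counting the open slots in two ways shows that $\Sigma$ is even.

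At least $\ell=\lceil\eps_2^3n\rceil$ vertices of $Y$ have positive excess. If there is a loose vertex, this follows from Lemma \ref{loose}. Otherwise $I>\eps_6n$, so $\sum_xt'_x\ge\eps_3n$, and moreover $\sum_xt'_x\ge n/100$ if $b>0$. Hence at least $\eps_3n$ arcs were chosen in (d), and by construction they have at least $\ell$ distinct heads in $Y$.

Set aside one unit of excess at each of $\ell$ such vertices. Remove all other excess by discards, taking an odd color whenever possible and an evenly chosen color otherwise. Each color is discarded $O(\eps_1n)$ times, since discarding an odd color makes it even. A color that is not odd is discarded only when $O(\eps_1n)$ colors are odd, so $\Sigma$ stays nonnegative. In the end there are $\ell-\Sigma$ odd colors.

List each odd color once and $\Sigma/2$ other standard colors twice. There is a perfect matching between this list and the $\ell$ chosen vertices in which each color is open at its partner. Discard these $\ell$ slots. Now all excesses in $Y$ are $0$ and no color is odd, so Corollary \ref{finish} completes the coloring.
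\end{proof}

By Lemma \ref{types}, one of Lemmas \ref{typeA}, \ref{typeB}, \ref{typeC1} and \ref{typeC2} applies to $L$. Hence $G$ has an $L$-coloring, and Theorem \ref{main} is proved. \qed

\end{document}
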